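\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Sh}{{\rm Sh}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{deflem}[theorem]{Definition and Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewenvironment{proof}{\noindent{\bf Proof:}}{\mbox{}\hfill$\Box$\medskip}

\title{Uniformly bounded cocycles and derivations\\ on $C^*$-algebras of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Many holomorphically closed subalgebras of $C^*$-algebras are domains of closed derivations. On a group algebra, derivations come from cocycles. Recall that a cocycle for a representation $\pi$ of a group $\Gamma$ on a Hilbert space $H$ is a map $b:\Gamma\to H$ with $b(gh)=b(g)+\pi(g)b(h)$. It is proper if $\|b(g)\|\to\infty$ as $g$ leaves the finite subsets of $\Gamma$.

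A word-hyperbolic group may have property (T), and then all cocycles of its unitary representations are bounded. In \cite{Pu} Puschnigg found a substitute, the canonical quasiderivation
$$
\Delta(u_g)\,=\,\sum_{h\in[1,g]}u_h\otimes u_{h^{-1}g},
$$
where $[1,g]$ is a chosen geodesic. It satisfies the Leibniz rule only in the form of an inequality between unconditional norms. The smooth subalgebras built from it are used in the theory of delocalized eta invariants \cite{CWXY}.

One may ask for an honest derivation of the same size. For this purpose $\pi$ need not be unitary. It suffices that $\pi$ is uniformly bounded, i.e.\ $\sup_g\|\pi(g)\|<\infty$, because then its tensor product with the regular representation extends to the reduced $C^*$-algebra. This leads to a conjecture of Shalom (see \cite{No}): {\it every word-hyperbolic group admits a proper cocycle for a uniformly bounded representation on a Hilbert space.}

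We prove Shalom's conjecture. Our cocycle has the same size as the quasiderivation: $\|b(g)\|^2$ is comparable to the word length of $g$. The main result, Theorem 5.4, is more general. It applies to the full automorphism group of any uniformly fine hyperbolic graph, and such a graph may have vertices of infinite valence. We draw two further consequences from it.

The first is a combination theorem. A relatively hyperbolic group has a proper cocycle for a uniformly bounded Hilbert space representation if and only if each of its peripheral subgroups has one. The unitary analogue is false.

The second concerns operator algebras. Every reduced crossed product by a hyperbolic group carries a closed derivation which plays the role of $\Delta$ and whose domain is holomorphically closed. Neither rapid decay nor an unconditional completion is involved.

Earlier results weaken one of the requirements of the conjecture or restrict the group. Yu \cite{Yu} constructed proper isometric actions of hyperbolic groups on $\ell^p$ for large $p$, and Chatterji and Dahmani \cite{CD} treated the relatively hyperbolic case. Proper uniformly Lipschitz actions on $\ell^1$ or on subspaces of $L^1$ were obtained by Vergara \cite{Ve}, Dru\c tu and Mackay \cite{DM}, and Gartland \cite{Ga}. On Hilbert space, Lafforgue \cite{La} constructed affine actions of hyperbolic groups without fixed point whose linear part grows polynomially. Nishikawa \cite{Ni} proved the conjecture for $Sp(n,1)$, and hence for its lattices, using Sobolev spaces on the boundary sphere. We do not know of an earlier proof for hyperbolic groups in general.

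We obtain $H$ by completing the space of finitely supported measures of total mass zero. For a tree one sums the squares of the masses of the half-trees. For a general graph the half-trees have to be replaced by other test functions, and we need these to have two properties.

The first is that there are only boundedly many of them at each place. This is Cannon's finiteness of cone types \cite{Ca}, which also underlies Lafforgue's norms. The second is that they become constant at an exponential rate along every geodesic. This is the effect of Mineyev's averaging procedure \cite{Mi}, which was adapted to fine graphs in \cite{CD}. Either property alone is insufficient. Characteristic functions of cones do not become constant, which causes polynomial growth. Functions obtained by averaging towards a base point change a little, at exponentially many places, when the base point moves.

Our test functions are the hitting probabilities of a random flow towards a vertex, and we use the flows towards {\it all} vertices at once. They are still boundedly many at each place, and each of them has an exact expansion, with exponentially decreasing coefficients, in the test functions adapted to any given base point. So no small error terms have to be summed, and a change of base point amounts to convolution with a summable kernel along one geodesic.

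\section{Fine hyperbolic graphs}

\subsection{Angles}

Let $X$ be a connected graph without loops or multiple edges. We identify it with its set of vertices, write $d$ for the path metric, and put $(x|y)_u=\frac12(d(u,x)+d(u,y)-d(x,y))$. A {\bf circuit} is an embedded closed path.

\begin{definition}
The graph $X$ is {\bf hyperbolic} if, for some integer $\delta\geq1$,
$$
(x|z)_u\,\geq\,\min\{(x|y)_u,(y|z)_u\}-\delta\qquad\forall\,u,x,y,z\in X.
$$
It is {\bf uniformly fine} if for every $n$ the number of circuits of length at most $n$ through an edge is bounded independently of the edge.
\end{definition}

Graphs of bounded valence are uniformly fine. So are coned-off Cayley graphs of relatively hyperbolic groups \cite{Bo}, \cite{Hr}. Until the end of section 5 we fix a uniformly fine hyperbolic graph $X$. All constants depend only on $\delta$ and on the bounds in 2.1. The value of the constant $C$ may change from line to line.

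The {\bf angle} between two edges $vx$ and $vx'$ is the distance from $x$ to $x'$ in the graph $X\setminus\{v\}$. It may be infinite.

\begin{deflem}
For edges $e,e'$ let $\rho(e,e')\in[0,\infty]$ be the infimum of the sums of the angles along chains $e=e_0,\ldots,e_k=e'$ in which consecutive edges are distinct and share a vertex. We say that $e'$ is {\bf within} $s$ of $e$ if $\rho(e,e')\leq s$.
\begin{itemize}
\item[a)] The number of edges within $s$ of $e$ is bounded in terms of $s$.
\item[b)] Two edges of a circuit of length $n$ are within $n^2$ of each other.
\item[c)] Let $\rho(e,e')\leq s$. Any endpoint of $e$ is joined to any endpoint of $e'$ by a path of length at most $s+1$ whose edges are within $s$ of $e$. If both endpoints differ from a vertex $v$, they are also joined by a path of length at most $3s+1$ which avoids $v$.
\end{itemize}
\end{deflem}

\begin{proof}
Two distinct adjacent edges of finite angle $\alpha$ satisfy $\alpha\geq1$ and lie on a circuit of length $\alpha+2\leq3\alpha$. A chain of total angle at most $s$ therefore has at most $s$ steps. This gives a) and the first part of c). Consecutive edges of a circuit of length $n$ have angle less than $n$, which gives b). For the last assertion choose an endpoint different from $v$ on each edge of the chain. Join consecutive ones inside the corresponding circuit, which remains connected when $v$ is removed.
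\end{proof}

A {\bf direction} from $v$ to a vertex $y\neq v$ is the first edge of a geodesic from $v$ to $y$. We quote two standard facts, the conical thinness of triangles and the lemma on large angles. They are usually stated in terms of angles and cones, and those statements imply the following ones.

\begin{theorem} (Dahmani), see \cite{Da}, section 1, and \cite{CD}, section 1.\\
There is an integer $\nu$, depending only on $\delta$, with the following properties.
\begin{itemize}
\item[a)] Every edge of a side of a geodesic triangle is within $\nu$ of an edge of one of the other two sides.
\item[b)] Let two geodesics from $v$ to $y$ and to $y'$ begin with edges $e,e'$ such that $\rho(e,e')>\nu$. Then their union is a geodesic, and every geodesic from $y$ to $y'$ contains $v$.
\end{itemize}
\end{theorem}

We enlarge $\nu$ so that $\nu\geq(16\delta+2)^2$.

\subsection{Geodesics with a common origin}

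Fix a vertex $u$, called the {\bf source}. The {\bf level} of a vertex is $|y|=d(u,y)$. An edge is {\bf radial of level $t$} if its lower endpoint has level $t-1$ and its upper endpoint has level $t$. For a geodesic $\gamma$ starting at $u$ we denote by $\gamma(t)$ its vertex and by $\gamma_t$ its edge of level $t$.

\begin{lemma}
Let $\gamma,\gamma'$ be geodesics from $u$ to $y$ and to $y'$.
\begin{itemize}
\item[a)] If $t\leq(y|y')_u-2\delta$, or if $y=y'$, then $\rho(\gamma_t,\gamma'_t)\leq\nu$.
\item[b)] Suppose that $|y|=|y'|=n$ and $\rho(\gamma_n,\gamma'_n)\leq s$. Then $\rho(\gamma_t,\gamma'_t)\leq\nu$ for $t\leq n-s-1-2\delta$, and $\rho(\gamma_t,\gamma_t')\leq\omega(s)$ for all $t\leq n$, where $\omega(s)$ depends only on $s$ and $\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
a) For $i\leq(y|y')_u$ hyperbolicity gives $d(\gamma(i),\gamma'(i))\leq4\delta$. A geodesic between these two vertices, which we call a bridge, stays between the levels $i-2\delta$ and $i+2\delta$. Take a lower bridge at $i=\max(0,t-1-2\delta)$ and an upper bridge at $i=\min(|y|,t+2\delta)$. Together with the parts of $\gamma,\gamma'$ between them they form a closed path of length at most $16\delta+2$. Its only radial edges of level $t$ are $\gamma_t$ and $\gamma'_t$.

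If these are distinct, then $\gamma_t$ is traversed once, so it lies on a circuit contained in the closed path. A circuit contains an even number of radial edges of level $t$. Hence this circuit contains $\gamma'_t$, and 2.2 b) applies.

b) By 2.2 c) we have $(y|y')_u\geq n-s-1$, so the first assertion follows from a). For the remaining values of $t$ replace the upper bridge by the path $\alpha$ from $y$ to $y'$ given by 2.2 c). The resulting closed path has length at most some $\ell=\ell(s,\delta)$. If $\gamma_t\neq\gamma_t'$, each of these two edges belongs to $\alpha$, or lies on a circuit of length at most $\ell$ together with the other one or with an edge of $\alpha$. Thus either $\rho(\gamma_t,\gamma_t')\leq\ell^2$, or both edges are within $\ell^2+s$ of $\gamma_n$.
\end{proof}

\section{The canonical flow}

Put $L=3\nu+2\delta+1$.

\begin{definition}
Let $u$ be a source and $y\neq u$. Denote by $D_u(y)$ the set of radial edges with upper endpoint $y$. If $L$ does not divide $|y|$, put $E_u(y)=D_u(y)$. Otherwise let $E_u(y)$ be the set of radial edges of level $|y|$ which are within $2\nu$ of some edge of $D_u(y)$.

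The {\bf canonical flow} towards $u$ is the Markov chain which moves from $y$ to the lower endpoint of a uniformly chosen edge of $E_u(y)$, and stops at $u$.
\end{definition}

By 2.4 a) and 2.2 a), all sets $E_u(y)$ have at most $M$ elements, for a constant $M\geq2$. A {\bf trajectory} from $y$ consists of vertices $y=z_n,\ldots,z_0=u$ with $|z_t|=t$, and edges $a_t\in E_u(z_t)$ with lower endpoint $z_{t-1}$. So the flow follows a geodesic, except for a small sidestep at every $L$-th level. We drop the index $u$ when the source is clear. Put
\begin{equation}
\kappa=\max(3\nu,\omega(3\nu)),\qquad\Theta=6(\kappa+\nu)+2.
\end{equation}

\begin{lemma}
Let $(z_t,a_t)$ be a trajectory from $y$ and let $\gamma$ be any geodesic from $u$ to $y$. For $1\leq t\leq|y|$, the edge $a_t$ and all edges of $D(z_t)$ are within $\kappa$ of $\gamma_t$. If $L$ divides $t$, all edges of $D(z_t)$ are within $\nu$ of $\gamma_t$.
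\end{lemma}

\begin{proof}
Before its first sidestep the trajectory follows a geodesic. Up to that moment every edge of $D(z_t)$ lies on a geodesic from $u$ to $y$, so it is within $\nu$ of $\gamma_t$ by 2.4 a).

Suppose now that $L$ divides $t$ and that the edges of $D(z_t)$ are within $\nu$ of $\gamma_t$. Then $a_t$ is within $3\nu$ of $\gamma_t$. Let $\max(1,t-L)\leq j<t$. The edges $a_t,\ldots,a_{j+1}$, followed by any edge of $D(z_j)$, are part of a geodesic which starts at $u$ and ends with $a_t$. We compare it with $\gamma$ by 2.4 b). This shows that the edges of $D(z_j)$ are within $\omega(3\nu)$ of $\gamma_j$, and within $\nu$ of it if $j=t-L$. The lemma follows by descending induction.
\end{proof}

\begin{lemma}
\begin{itemize}
\item[a)] Let $e,e'$ be edges at a vertex $v$ with $\rho(e,e')>\Theta$. If $z$ is an endpoint of an edge within $\kappa+\nu$ of $e$, and also of an edge within $\kappa+\nu$ of $e'$, then $z=v$.
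\item[b)] Let $e,e'$ be directions from $v$ to $u$ and to $y$ with $\rho(e,e')>\Theta$. Then every trajectory from $y$ contains $v$.
\end{itemize}
\end{lemma}

\begin{proof}
If $z\neq v$ in a), then 2.2 c) joins the outer endpoints of $e$ and $e'$ to $z$ by paths of length at most $3(\kappa+\nu)+1$ avoiding $v$. The angle between $e$ and $e'$ is then at most $\Theta$, a contradiction. In b), by 2.3 b) there is a geodesic $\gamma$ from $u$ to $y$ with $\gamma_t=e$ and $\gamma_{t+1}=e'$. The vertex $z_t$ is an endpoint of $a_{t+1}$ and of the edges of $D(z_t)$. So $z_t=v$ by 3.2 and a).
\end{proof}

\begin{lemma}
There is a constant $R_0$ with the following property. Let $\gamma$ be a geodesic from $u$ to $y$, let $1\leq t\leq|y|$ and let $y'\in X$. Suppose that no geodesic from $y$ to $y'$ has an edge within $R_0$ of $\gamma_t$. Then one of the following holds:
\begin{itemize}
\item[i)] $(y|y')_u\geq t+1+2\delta$;
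\item[ii)] some vertex $v$ with $|v|\geq t$ lies on all geodesics from $u$ to $y$ and to $y'$, and on all trajectories from $y$ and from $y'$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $K=\nu+2\delta+2$ and $R_0=K(\Theta+\nu)+\Theta$. Let $j\geq t$ be minimal such that $j=t+K$, or $j=|y|$, or $\rho(\gamma_j,\gamma_{j+1})>\Theta+\nu$. Then $\rho(\gamma_t,\gamma_j)\leq R_0-\Theta$.

Suppose that $j=t+K$. By 2.3 a) and the hypothesis, $\gamma_j$ is within $\nu$ of an edge of a geodesic from $u$ to $y'$. That geodesic thus has a vertex at distance at most $\nu+1$ from $\gamma(j)$. The triangle inequality gives $(y|y')_u\geq j-\nu-1$, which is i).

In the other two cases put $v=\gamma(j)$. By 2.3 b) and 3.3 b), $v$ lies on all geodesics from $u$ to $y$ and on all trajectories from $y$. If $y'=v$ we are done. Otherwise let $e'$ be a direction from $v$ to $y'$. It lies on a geodesic from $y$ to $y'$ if $y=v$. By 2.3 b) it also does so if $y\neq v$ and $\rho(\gamma_j,e')\leq\Theta$, because then $\rho(\gamma_{j+1},e')>\nu$. The hypothesis therefore forces $\rho(\gamma_j,e')>\Theta$. Now 2.3 b) and 3.3 b) apply to $y'$ as well, and ii) holds.
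\end{proof}

\section{Test functions and Hilbert norms}

Put $R=\kappa+\nu+\Theta$ and $R_1=R_0+\kappa$.

\begin{definition}
For $x\neq u$ let $\varphi^u_x(y)$ be the probability that the canonical flow towards $u$, started at $y$, visits $x$. The starting point counts as visited.

Let $e$ be an edge which is radial of level $t$ for the source $u$. Denote by $I(u,e)$ the set of vertices $x$ of level $t$ or $t+1$ such that $D_u(x)$ contains an edge within $R$ of $e$. A {\bf test function at $e$} of {\bf size} at most $s$ is a function
\begin{equation}
f\,=\,\sum_{x\in I(u,e)}c_x\,\varphi^u_x,\qquad|c_x|\leq s,
\end{equation}
where $u$ is any source for which $e$ is radial.
\end{definition}

The sets $I(u,e)$ have bounded cardinality. The next result is the reason why the norms below are Hilbertian.

\begin{prop}
Fix an edge $e$. As $u$ runs through the sources for which $e$ is radial, at most $C$ different families $(\varphi^u_x)_{x\in I(u,e)}$ occur.
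\end{prop}

\begin{proof}
Put $R_2=R+\kappa+\omega(2\nu)+\nu$, and let $B$ be the set of endpoints of the edges within $R_2$ of $e$. Fix an endpoint $p$ of $e$. Attach to $u$ the function $d(u,\cdot)-d(u,p)$ on $B$ and the residue of $d(u,p)$ modulo $L$. By 2.2 these data take at most $C$ values. We show that they determine the family.

Let $u,u'$ have the same data. Then $d(u,\cdot)-d(u',\cdot)$ equals a constant $c\in L\mathbb Z$ on $B$. In particular $I(u,e)=I(u',e)$. This difference changes by $2$ along each edge of a geodesic from $u$ to $u'$, so no such edge is within $R_2$ of $e$.

Let $W$ be the set of vertices $w$ such that some geodesic from $u$ to $w$ has an edge within $R_2-\nu$ of $e$. For $w\in W$, by 2.3 a), any geodesic from $u'$ to $w$ has an edge within $R_2$ of $e$. Hence $d(u,w)=\min_{q\in B}(d(u,q)+d(q,w))$, and likewise for $u'$. It follows that
\begin{equation}
d(u,w)-d(u',w)\,=\,c\qquad\forall\,w\in W.
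\end{equation}

Now let $x\in I(u,e)$, and let $y\neq x$ satisfy $\varphi^u_x(y)>0$. Levels refer to $u$, so $|y|>|x|$. Take $a\in E_u(y)$ and $a'\in D_u(y)$ with $\rho(a,a')\leq2\nu$, where $a'=a$ if $L$ does not divide $|y|$. Consider geodesics which start at $u$ and end with $a'$ and with $a$. By 3.2, the edge of level $|x|$ of the first is within $R+\kappa$ of $e$. By 2.4 b), that of the second is within $R_2-\nu$ of $e$. So all endpoints of $a$ and $a'$ lie in $W$. By (4.2) we get $a'\in D_{u'}(y)$ and $a\in E_{u'}(y)$.

Thus $E_u(y)\subset E_{u'}(y)$ for all such $y$. Every piece of trajectory from $y$ to $x$ for the source $u$ is therefore one for $u'$, and $\varphi^{u'}_x(y)>0$. By symmetry $\varphi^u_x$ and $\varphi^{u'}_x$ have the same support, and $E_u(y)=E_{u'}(y)$ for all $y\neq x$ in this support. At such a point each function is the average of its values at the lower endpoints of these edges. Induction on the level gives $\varphi^u_x=\varphi_x^{u'}$.
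\end{proof}

Denote by $\C_0X$ the space of finitely supported functions $\mu:X\to\C$ with $\sum_y\mu(y)=0$. We write $\mu(f)=\sum_y\mu(y)f(y)$.

\begin{definition}
Let $o\in X$ be a base point. The {\bf shadow} $\Sh_o(e)$ is the set of vertices $y$ such that some geodesic from $o$ to $y$ has an edge within $R_1$ of $e$. A test function at $e$ is {\bf $o$-admissible} if it is constant outside $\Sh_o(e)$.

For $\mu\in\C_0X$ let $q(e,\mu)$ be the supremum of $|\mu(f)|$ over all test functions $f$ at $e$ of size at most one. Let $q_o(e,\mu)$ be the supremum over the $o$-admissible ones. Put
\begin{equation}
\|\mu\|_o^2\,=\,\sum_e q_o(e,\mu)^2.
\end{equation}
\end{definition}

\begin{prop}
The expression (4.3) defines a norm on $\C_0X$ which is equivalent, up to a factor $C$, to a norm given by a scalar product. Moreover
\begin{equation}
C^{-1}d(o,y)\,\leq\,\|\delta_y-\delta_o\|_o^2\,\leq\,C\,d(o,y)\qquad\forall\,y\in X.
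\end{equation}
\end{prop}

\begin{proof}
We have $q_o(e,\mu)=0$ unless $\Sh_o(e)$ meets the support of $\mu$. By 2.4 a) and 2.2 a), a vertex $y$ lies in at most $C\,d(o,y)$ shadows. So the sum (4.3) is finite. Test functions of size at most one are bounded by $C$, and the upper bound in (4.4) follows.

Consider one of the families of 4.2, with index set $I$. The coefficient vectors which give $o$-admissible functions form a linear subspace of $\C^I$. The Euclidean norm of the functional $(c_x)\mapsto\mu(\sum c_x\varphi_x^u)$ on this subspace is a Hilbertian seminorm in $\mu$. The number of families and the cardinality of $I$ are bounded. Hence $q_o(e,\mu)^2$ is comparable, uniformly in $e$, to the sum of the squares of these seminorms. Summing over $e$ we obtain the scalar product.

Now take $o$ as the source. By 3.2 the function $\varphi^o_x$ vanishes outside $\Sh_o(e)$ for $e\in D_o(x)$. So it is an $o$-admissible test function at $e$. If $\mu\neq0$ and $x$ has maximal level in the support of $\mu$, then $x\neq o$ and $\mu(\varphi_x^o)=\mu(x)\neq0$. Thus we have a norm.

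Finally let $1\leq t\leq d(o,y)$. The numbers $\varphi^o_x(y)$ with $|x|=t$ add up to one, and by 3.2 at most $C$ of them are nonzero. Since $\varphi_x^o(o)=0$, some radial edge $e$ of level $t$ satisfies $q_o(e,\delta_y-\delta_o)\geq C^{-1}$. This gives the lower bound in (4.4).
\end{proof}

\section{Estimates along geodesics}

We want to expand an arbitrary test function in $o$-admissible ones. Fix a source $u$, a base point $o$ and a geodesic $\gamma$ from $u$ to $o$. Put $m=|o|$ and write $\varphi_x=\varphi_x^u$.

For $1\leq t\leq m$ let $N_t$ be the set of vertices of level $t$ which lie on a trajectory starting
\begin{itemize}
\item either at a vertex $\gamma(j)$ with $j\geq t$,
\item or at a vertex $y$ with $(y|o)_u\geq t+2\delta$.
\end{itemize}
Put $N_t=\emptyset$ for $t>m$. Note that $N_m=\{o\}$ if $m\geq1$.

\begin{lemma}
Let $t\geq1$.
\begin{itemize}
\item[a)] Every step of the flow from $N_{t+1}$ leads to $N_t$.
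\item[b)] For $z\in N_t$, all edges of $E(z)$, and in particular those of $D(z)$, are within $\kappa+\nu$ of $\gamma_t$. If $L$ divides $t$, then $\gamma_t\in E(z)$.
\item[c)] If $t<m$ and $\rho(\gamma_t,\gamma_{t+1})>\Theta$, every step from $N_{t+1}$ leads to $\gamma(t)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part a) holds by definition. For b), let $z$ lie on a trajectory from one of the listed starting points, and let $\gamma'$ be a geodesic from $u$ to that point. Then $\rho(\gamma'_t,\gamma_t)\leq\nu$ by 2.4 a). Every edge of $E(z)$ continues the trajectory, so the first claim follows from 3.2. If $L$ divides $t$, the same lemma puts the edges of $D(z)$ within $2\nu$ of $\gamma_t$, so that $\gamma_t\in E(z)$. Part c) follows from a), b) and 3.3 a).
\end{proof}

For a function $f$ on $X$ put
\begin{equation}
F_t[f]=\sum_{z\in N_t}\big(f(z)-f(o)\big)\varphi_z,\qquad
G_t[f]=F_t[f]-F_{t+1}[f],\qquad
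\Phi_t=\sum_{z\in N_t}\varphi_z.
\end{equation}
Let $\theta=(1-1/M)^{1/L}<1$.

\begin{lemma}
Let $x$ be a vertex of level $n\geq1$ and put $\varphi=\varphi_x$.
\begin{itemize}
\item[a)] If $x\notin N_n$, then $\varphi$ is an $o$-admissible test function at every $e\in D(x)$, and $F_t[\varphi]=0$ for all $t\geq n$.
\item[b)] If $x\in N_n$, then
\begin{equation}
\varphi\,=\,\varphi(o)\,\Phi_n+\sum_{t=n}^mG_t[\varphi].
\end{equation}
Here $\Phi_n$ is an $o$-admissible test function at $\gamma_n$ of size at most one, and $G_t[\varphi]$ is an $o$-admissible test function at $\gamma_t$ of size at most $C\theta^{t-n}$. If $G_t[\varphi]\neq0$, then $\rho(\gamma_n,\gamma_t)\leq\Theta\,(t-n)$.
\end{itemize}
\end{lemma}

\begin{proof}
a) Let $y\notin\Sh_o(e)$, and suppose that a trajectory from $y$ visits $x$. Let $\gamma'$ be a geodesic from $u$ to $y$. Then $\gamma'_n$ is within $\kappa$ of $e$, so 3.4 applies to $\gamma'$, the level $n$ and $y'=o$. In case i) we get $x\in N_n$. In case ii) the trajectory passes through a vertex $\gamma(j)$ with $j\geq n$, and again $x\in N_n$. Both are excluded, so $\varphi$ vanishes outside $\Sh_o(e)$. By 5.1 a), $\varphi$ vanishes on $N_t$ for $t\geq n$. It also vanishes at $o$, which lies in $N_m$ if $m\geq n$ and has smaller level than $x$ otherwise. So $F_t[\varphi]=0$.

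b) Among the vertices of level $n$, the function $\varphi$ is the characteristic function of $x$. Thus $F_n[\varphi]=\varphi-\varphi(o)\Phi_n$, and (5.2) is a telescoping sum.

{\it Size.} Let $t\geq n$. By 5.1 a), each value of $\varphi$ on $N_{t+1}$ is an average of values on $N_t$. If $L$ divides $t+1$, then by 5.1 b) all these averages give weight at least $1/M$ to the same vertex $\gamma(t)$. The oscillation of $\varphi$ on $N_t$ therefore never increases with $t$, and it is multiplied by at most $1-1/M$ at every $L$-th level. Since $\varphi(o)$ is an average of values on $N_t$, we find
\begin{equation}
|\varphi(z)-\varphi(o)|\,\leq\,C\theta^{t-n}\qquad\forall\,z\in N_t.
\end{equation}

{\it Location.} Suppose that $\rho(\gamma_t,\gamma_{t+1})>\Theta$ for some $t$ with $n\leq t<m$. By 5.1 c) the function $\varphi$ is constant on $N_{t+1}$, so $F_j[\varphi]=0$ for all $j>t$. This proves the last assertion. It also shows that either $F_{t+1}[\varphi]=0$ or $\rho(\gamma_t,\gamma_{t+1})\leq\Theta$. In both cases 5.1 b) shows that $G_t[\varphi]$ involves only functions $\varphi_z$ with $z\in I(u,\gamma_t)$. So it is a test function at $\gamma_t$, whose size is bounded by (5.3). Similarly $\Phi_n$ is a test function at $\gamma_n$.

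{\it Admissibility.} Let $n\leq t\leq m$ and $y\notin\Sh_o(\gamma_t)$. Apply 3.4 to $\gamma$, the level $t$ and the vertex $y$. There are two possibilities.

In the first, every trajectory from $y$ passes through $N_{t+1}$. This covers case i), and case ii) with $|v|>t$. The Markov property then gives
$$
F_t[\varphi](y)\,=\,\varphi(y)-\varphi(o)\,=\,F_{t+1}[\varphi](y).
$$
In the second, all trajectories from $y$ and from $o$ pass through $v=\gamma(t)$. Then $\varphi(z)=\varphi(v)=\varphi(o)$ for every vertex $z$ of level at least $t$ on a trajectory from $y$. Hence $F_t[\varphi](y)=F_{t+1}[\varphi](y)=0$.

In both cases $G_t[\varphi](y)=0$ and $\Phi_t(y)=1$.
\end{proof}

For vertices $o,o'$ let $\Lambda(o,o')$ be the set of edges which are within $R_1+\nu$ of an edge of some geodesic from $o$ to $o'$.

\begin{prop}
For all $o,o'\in X$ and $\mu\in\C_0X$,
\begin{equation}
\sum_{e\in\Lambda(o,o')}q(e,\mu)^2\,\leq\,C\,\|\mu\|_o^2,
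\end{equation}
\begin{equation}
q_{o'}(e,\mu)\,\leq\,C\sum_{\rho(e,e')\leq C}q_o(e',\mu)\qquad\forall\,e\notin\Lambda(o,o').
\end{equation}
\end{prop}

\begin{proof}
Let $f=\sum c_x\varphi^u_x$ be a test function at $e$ of size at most one, and let $t_0$ be the level of $e$. Choose a geodesic $\gamma$ from $u$ to $o$ and apply 5.2 to each $x\in I(u,e)$. This writes $f$ as a sum of $o$-admissible test functions of two kinds:
\begin{itemize}
\item boundedly many multiples of functions $\varphi_x$ and $\Phi_{|x|}$, of size at most one, at edges within $R+\kappa+\nu$ of $e$;
\item the functions $c_xG_t[\varphi_x]$ at $\gamma_t$, for $x\in N_{|x|}$ and $t\geq|x|$, of size at most $C\theta^{t-t_0}$.
\end{itemize}
For a term of the second kind, $\gamma_{|x|}$ is within $R+\kappa+\nu$ of $e$ by 5.1 b). So $d(e,\gamma_t)\leq t-t_0+C$, where $d$ also denotes the distance between edges as subsets of $X$. Choosing $f$ to realize $q(e,\mu)$, which is possible by 4.2, we get
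\begin{equation}
q(e,\mu)\,\leq\,C\sum_{e'\in S(e)}\theta^{\,d(e,e')}\,q_o(e',\mu).
\end{equation}
Here $S(e)$ is the union of a geodesic and a set of at most $C$ edges.

A geodesic has at most $2k+3$ edges at distance at most $k$ from a given edge. Hence $\sum_{e'\in S(e)}\theta^{d(e,e')}\leq C$. By 2.4 a), the set $\Lambda(o,o')$ consists of edges within $R_1+2\nu$ of one fixed geodesic. So we also have $\sum_{e\in\Lambda(o,o')}\theta^{d(e,e')}\leq C$ for every $e'$. The Cauchy--Schwarz inequality now turns (5.6) into (5.4).

To prove (5.5), let $e\notin\Lambda(o,o')$ and suppose that $f$ is $o'$-admissible. Note that $o\notin\Sh_{o'}(e)$. Put $T=t_0+R_1+\kappa+2\nu+3$. We claim that $N_T$ is disjoint from $\Sh_{o'}(e)$.

Suppose that $z\in N_T\cap\Sh_{o'}(e)$. Apply 2.3 a) to a triangle with corners $o,o',z$. Since $e\notin\Lambda(o,o')$, some geodesic from $o$ to $z$ has an edge within $R_1+\nu$ of $e$. It therefore has a vertex of level at most $t_0+R_1+\nu+1$. On the other hand $d(z,\gamma(T))\leq\kappa+\nu+1$ by 5.1 b), so all vertices of this geodesic have level at least $(o|z)_u\geq T-\kappa-\nu-1$. This contradicts the choice of $T$.

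Thus $f(z)=f(o)$ for all $z\in N_T$. The terms of the second kind with $t\geq T$ add up to
$$
\sum_xc_x\,F_T[\varphi_x]\,=\,F_T[f]\,=\,0,
$$
where we used 5.2 a) for the vertices $x\notin N_{|x|}$. Only boundedly many terms remain. By the last assertion of 5.2 b), the nonzero ones are located within $C$ of $e$. This proves (5.5).
\end{proof}

We can now prove the main result.

\begin{theorem}
Let $X$ be a uniformly fine hyperbolic graph and let $o\in X$. There are a Hilbert space $H$, a representation $\pi$ of ${\rm Aut}(X)$ on $H$ and a cocycle $b:{\rm Aut}(X)\to H$ such that
\begin{equation}
\|\pi(g)\|\,\leq\,C,\qquad C^{-1}d(o,go)\,\leq\,\|b(g)\|^2\,\leq\,C\,d(o,go)
\end{equation}
for all $g\in{\rm Aut}(X)$. The constant $C$ depends only on the hyperbolicity constant and the fineness bounds of $X$.
\end{theorem}

\begin{proof}
We have $q_{o'}\leq q$. Add (5.4) to the sum of the squares of (5.5), and use 2.2 a). This gives
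\begin{equation}
\|\mu\|_{o'}\,\leq\,C\,\|\mu\|_o\qquad\forall\,o,o'\in X,\ \forall\,\mu\in\C_0X.
\end{equation}
The definitions in sections 3 and 4 involve no choices, so $\|g\mu\|_o=\|\mu\|_{g^{-1}o}$ for $g\in{\rm Aut}(X)$. By (5.8) the translations of $\C_0X$ are uniformly bounded for $\|-\|_o$. Let $H$ be the completion of $\C_0X$, equipped with the scalar product of 4.4, and let $\pi$ be the extension of the translation action. Then $b(g)=\delta_{go}-\delta_o$ is a cocycle, and its norm is given by (4.4).
\end{proof}

\section{Consequences}

\subsection{Proper cocycles}

Applying 5.4 to a Cayley graph we obtain Shalom's conjecture.

\begin{cor}
Let $\Gamma$ be a word-hyperbolic group with word length $l_S$. There is a uniformly bounded representation of $\Gamma$ on a Hilbert space with a cocycle $b$ such that
$$
C^{-1}\,l_S(g)\,\leq\,\|b(g)\|^2\,\leq\,C\,l_S(g)\qquad\forall\,g\in\Gamma.
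$$
In particular, $\Gamma$ acts properly on a Hilbert space by uniformly Lipschitz affine maps.
\end{cor}

For a relatively hyperbolic group, 5.4 gives a cocycle which measures the distance in the coned-off graph. The next result adds the missing peripheral part.

\begin{theorem}
Let $\Gamma$ be a finitely generated group which is hyperbolic relative to subgroups $P_1,\ldots,P_r$. Then $\Gamma$ has a proper cocycle for a uniformly bounded Hilbert space representation if and only if every $P_i$ has one.
\end{theorem}

\begin{proof}
Necessity follows by restriction. Conversely, let $b_i:P_i\to H_i$ be such cocycles. In this proof $C$ may depend on them. Let $X$ be the coned-off Cayley graph. Its vertices are the elements of $\Gamma$ and the cosets $v=gP_i$, and each coset is joined by an edge $vx$ to each of its elements $x$. This graph is hyperbolic and fine \cite{Bo}, \cite{Hr}. It has finitely many orbits of edges, so it is uniformly fine.

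Let $P_i$ act on $H_i$ by the affine action defined by $b_i$. For $v=gP_i$ form the affine space $gP_i\times_{P_i}H_i$, and let $p_v(x)$ be the class of $(x,0)$ for $x\in v$. Give its space of translations $H_v$ the Hilbert norm obtained from some representative of $v$. Elements $g\in\Gamma$ induce uniformly bounded maps $H_v\to H_{gv}$, and
\begin{equation}
C^{-1}\|b_i(x^{-1}x')\|\,\leq\,\|p_v(x)-p_v(x')\|\,\leq\,C\,\|b_i(x^{-1}x')\|\qquad\forall\,x,x'\in v.
\end{equation}
By 2.2 a), these norms are bounded in terms of $s$ if $\rho(vx,vx')\leq s$.

Use the flow with source $v$. For $y\neq v$ we have $\sum_{x\in v}\varphi_x^v(y)=1$. By 3.2, only vertices $x$ with $vx$ within $\kappa$ of any given direction from $v$ to $y$ contribute. For a base point $o\in\Gamma$ choose a direction $e_v^o=vx_v^o$ from $v$ to $o$, and put
$$
B_v=\sum_{x\in v}\varphi_x^v\,p_v(x),\qquad
\xi_v^o=\sum_{\rho(vx,e_v^o)\leq\kappa+2\nu}\varphi_x^v\,\big(p_v(x)-p_v(x_v^o)\big),\qquad
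B_v^o=B_v-\xi_v^o.
$$
Then $\xi^o_v$ is bounded by $C$, and
\begin{equation}
B_v^o(y)=p_v(x_v^o)\quad\text{if a direction from $v$ to $y$ is within $2\nu$ of $e_v^o$.}
\end{equation}
Let $\mu\in\C_0X$ be supported in $\Gamma$. Its total mass is zero, so $\mu(B_v^o)$ is a vector in $H_v$. By (6.2) and 2.3 b), this vector vanishes for all but finitely many $v$.

We claim that, for any $o,o'\in\Gamma$ and any choice of directions,
\begin{equation}
\sum_v\|\mu(B_v^{o'})-\mu(B_v^o)\|^2\,\leq\,C\,\|\mu\|_o^2.
\end{equation}
The difference inside the norm equals $\mu(\xi_v^o-\xi_v^{o'})$. Let $\eta\in H_v$ be a unit vector.

Suppose first that $\rho(e_v^o,e_v^{o'})\leq\nu$. Since $R\geq\kappa+3\nu$, the function $\langle\xi_v^o-\xi_v^{o'},\eta\rangle$ is a test function at $e_v^o$ of size at most $C$. If $y\notin\Sh_o(e_v^o)$, then $y\neq v$, and by 2.3 b) the directions from $v$ to $y$ are within $\nu$ of $e_v^o$. So (6.2) applies to both base points, and the test function is constant outside the shadow. Hence
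$$
\|\mu(\xi_v^o-\xi_v^{o'})\|\,\leq\,C\,q_o(e_v^o,\mu).
$$
Suppose next that $\rho(e_v^o,e_v^{o'})>\nu$. By 2.3 b) both edges belong to $\Lambda(o,o')$. The functions $\langle\xi_v^o,\eta\rangle$ and $\langle\xi_v^{o'},\eta\rangle$ are test functions of size at most $C$ at these edges. Hence
$$
\|\mu(\xi_v^o-\xi_v^{o'})\|\,\leq\,C\big(q(e_v^o,\mu)+q(e_v^{o'},\mu)\big).
$$
An edge contains at most one coset vertex. So (6.3) follows from (4.3) and (5.4).

Now put $o=1$ and
$$
N(\mu)^2\,=\,\|\mu\|_1^2+\sum_v\|\mu(B_v^1)\|^2.
$$
By 4.4 this norm is equivalent to one given by a scalar product. Translation by $g$ carries the construction for the base point $g^{-1}$, with a suitable choice of directions, to the construction for $1$. Thus (5.8) and (6.3) give $N(g\mu)\leq C\,N(\mu)$. On the completion we obtain a uniformly bounded representation with the cocycle $b(g)=\delta_g-\delta_1$.

It remains to see that $b$ is proper. Suppose that $N(b(g))\leq s$. By (4.4), a geodesic from $1$ to $g$ has length at most $Cs^2$. Let $x,v,x'$ be consecutive vertices on it, where $v$ is a coset of $P_i$. Then $B_v^1(1)$ is at distance at most $C$ from $p_v(x)$, and $B_v^1(g)$ is at distance at most $C$ from $p_v(x')$. By (6.1)$$
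\|b_i(x^{-1}x')\|\,\leq\,C(1+s).
$$
As the $b_i$ are proper, $g$ is a product of at most $Cs^2$ elements of a finite set which depends only on $s$. So there are only finitely many such $g$.
\end{proof}

The theorem applies whenever the peripheral subgroups have the Haagerup property, in particular when they are amenable. Nonuniform lattices in $Sp(n,1)$, $n\geq2$, have property (T) and virtually nilpotent peripheral subgroups. They show that ``uniformly bounded'' cannot be replaced by ``unitary''.

\subsection{Derivations and smooth subalgebras}

Let $\Gamma$ be a discrete group acting on a uniformly fine hyperbolic graph, and let $(H,\pi,b)$ be given by 5.4. Let $A$ be a $\Gamma$-$C^*$-algebra and put ${\cal B}=A\rtimes_r\Gamma$. On the Hilbert $\cal B$-module $H\otimes{\cal B}$ define, for $a\in A$, $g\in\Gamma$, $\xi\in H$ and $y\in\cal B$,
\begin{equation}
(au_g)\cdot(\xi\otimes y)\,=\,\pi(g)\xi\otimes au_g\,y,\qquad\partial(au_g)\,=\,b(g)\otimes au_g.
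\end{equation}

\begin{theorem}
\begin{itemize}
\item[a)] The left action (6.4) extends to a bounded action of $\cal B$.
\item[b)] The map $\partial$ is a closable derivation. The domain of its closure is dense and closed under holomorphic functional calculus in $\cal B$.
\item[c)] Let $\Gamma$ be word-hyperbolic, acting on its Cayley graph, and let $A=\C$. Let $\tau$ be the canonical trace and $\Delta$ the canonical quasiderivation. Then for $x\in\C\Gamma$ the quantities
$$
\tau(x^*x)+\tau\big(\langle\partial x,\partial x\rangle\big)\qquad\text{and}\qquad\|\Delta(x)\|^2_{\ell^2(\Gamma\times\Gamma)}
$$
agree up to a constant factor.
\end{itemize}
\end{theorem}

\begin{proof}
a) This is Fell's absorption argument. Represent $A$ faithfully on a Hilbert space $K$, and $\cal B$ on $\ell^2(\Gamma,K)$ by the regular representation. The operator $W=\bigoplus_h\pi(h)\otimes1$ on $\ell^2(\Gamma,H\otimes K)$ and its inverse have norm at most $C$. It commutes with $A$ and conjugates $1\otimes u_g$ to $\pi(g)\otimes u_g$. Hence
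$$
\Big\|\sum_g\pi(g)\otimes a_gu_g\Big\|\,\leq\,C^2\,\Big\|\sum_ga_gu_g\Big\|.
$$

b) The cocycle identity gives $\partial(xy)=\partial(x)y+x\cdot\partial(y)$. The Fourier coefficient maps $H\otimes{\cal B}\to H\otimes A$ are continuous and separate points. The $g$-th one sends $\partial(\sum a_hu_h)$ to $b(g)\otimes a_g$. So $\partial$ is closable. By a), the domain of its closure is a Banach algebra for a norm equivalent to the graph norm, and
$$
\|\partial(x^n)\|\,\leq\,C^2\,n\,\|x\|^{n-1}\,\|\partial x\|.
$$
Thus $\sum_{n\geq1}x^n$ converges in the domain whenever $\|x\|<1$. As the domain is dense, it is closed under holomorphic functional calculus (compare \cite{BC}).

c) For $x=\sum x_gu_g$ the two quantities equal $\sum(1+\|b(g)\|^2)|x_g|^2$ and $\sum(1+l_S(g))|x_g|^2$. Now apply 6.1.
\end{proof}

\end{document}
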